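\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,times,theorem,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\e}{{\rm e}}
\renewcommand{\i}{{\rm i}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{{\rm Re}\,}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\wt}{\widetilde}
\newcommand{\proof}{{\noindent\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}

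\begin{document}
\title{Scattering induced superdiffusion\\ in quantum and classical lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf\noindent Abstract.}
We consider one-dimensional driven lattice gases, quantum or classical, with a non-degenerate
finite range Markovian dynamics and stationary Bernoulli states. We prove that, wherever the current is
a function of the density with non-zero second derivative, density correlations spread on the
Kardar--Parisi--Zhang scale $t^{2/3}$ and the diffusivity grows like $t^{1/3}$. The upper and lower bounds
match up to constants. No integrability, attractiveness or weak asymmetry is assumed.

\section{Introduction}

Suppose that a gas on the one-dimensional lattice is driven by its environment, so that it carries a
current $j(\rho)$ at density $\rho$. A small disturbance of the stationary state of density $u$ then
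travels at the velocity $j'(u)$. If $j''(u)\neq0$, it has been expected since \cite{vBKS,KPZ} that the
disturbance spreads over a distance $t^{2/3}$, whatever the microscopic rules. The diffusivity $D(t)$
should thus grow like $t^{1/3}$.

For classical gases this is known for exactly solvable models and for some attractive ones, see e.g.\
\cite{FS,BS,BKS}. Quastel and Valk\'o \cite{QV1} proved it, in the sense of Laplace transforms, for finite range
exclusion processes whose jump rates do not depend on the surrounding particles (see also
\cite{QS}). For general rates they obtained $t^{1/4}\lesssim D(t)\lesssim t^{1/2}$ in the same sense
\cite{QV2}, by the method of \cite{LQSY}. As far as we know these bounds have not been improved.
Less is known for quantum gases, where the same scaling is under active study \cite{LLLXP}.
Ampelogiannis and Doyon \cite{AD} proved that the Onsager coefficient of driven nearest neighbor
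Lindblad spin chains is strictly positive. They conjectured that it is infinite and left this as an open problem.

We prove their conjecture with the sharp rate $t^{1/3}$, for interactions of any finite range
(Theorem~\ref{thm:main}). The result covers classical gases with general rates, for which it also
gives current fluctuations of order $t^{1/3}$ (Theorem~\ref{thm:current}).

We compare the quantum dynamics with a classical one, in the spirit of Bruneau, De Bi\`evre and Pillet \cite{BDP}. They let one electron interact
repeatedly with two-level atoms, through a coupling which trades a step of the electron for a quantum of the
atom. Tracing out the atoms reduces the transport problem to a classical biased random walk. We use a sequential update of
the bonds of a many-particle system, which can be written in terms of their coupling. This classical dynamics commutes with the
totally asymmetric simple exclusion process (TASEP). By expanding it in the scattering probability,
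we find that \emph{every} possible function $j(\rho)$ is the current of a local operator commuting with the TASEP.
A general gas differs from such an operator by a term which is controlled by the Dirichlet form, and this
allows us to transfer the known exponents of the TASEP.

Sections~\ref{sec:model} and~\ref{sec:results} contain the model and the results. The commuting operators are
constructed in Section~\ref{sec:ri} and compared with the true dynamics in Section~\ref{sec:comp}.
The two theorems are proved in Sections~\ref{sec:proof} and~\ref{sec:current}.

\section{Description of the model}\label{sec:model}

Each site $x\in\Z$ carries a copy of $\C^2$, with raising and lowering operators $\sigma_x^\pm$ and occupation
number $n_x=\sigma_x^+\sigma_x^-$. Translations are denoted by $\tau_x$. For a finite interval $J$ we set
$$
\cN_J=\sum_{x\in J}n_x,\qquad X_J=\sum_{x\in J}x\,n_x,\qquad\text{and}\qquad T_x=\sigma_{x+1}^+\sigma_x^-.
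$$
Let $\fA_J$ be the algebra of operators on $(\C^2)^{\otimes J}$ which commute with $\cN_J$. By the
Jordan--Wigner transformation, it is also the algebra of gauge invariant observables of spinless fermions in $J$.
The $n_x$ generate the subalgebra $\fD_J$ of diagonal operators, which we identify with functions of the
configuration $\eta\in\{0,1\}^J$. The Bernoulli state $\nu_\rho$ has density matrix
$\rho^{\cN_J}(1-\rho)^{|J|-\cN_J}$. It is a trace on $\fA_J$.

Fix an interval $\Lambda$, a Hamiltonian density $h=h^*\in\fA_\Lambda$ and finitely many jump operators
$L_\alpha\in\fA_\Lambda$. The Heisenberg dynamics is generated by $\cL=\sum_x\cL_x$, where $\cL_x$ is the
translate of
$$
\cL_0(A)=\i[h,A]+\sum_\alpha\Bigl(L_\alpha^*AL_\alpha-\frac12\{L_\alpha^*L_\alpha,A\}\Bigr).
$$
We write $L_{\alpha,x}=\tau_xL_\alpha$ and make two assumptions.

\medskip
\noindent{\bf(H1)} There is a local observable $o$ such that $\sum_\alpha[L_\alpha,L_\alpha^*]=\tau_1o-o$.

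\smallskip
\noindent{\bf(H2)} The hopping operator $T_0$ is a polynomial in the $L_{\alpha,x}$ and $L_{\alpha,x}^*$.
\medskip

\noindent
Assumption (H2) says that the noise can move a particle across any bond. Assumption (H1) is the local
detailed balance condition of \cite{AD}. Since
\begin{equation}\label{eq:div}
\nu_\rho(\cL_0A)=\nu_\rho\Bigl(\sum_\alpha[L_\alpha,L_\alpha^*]A\Bigr),
\end{equation}
it makes every $\nu_\rho$ stationary. Conversely, suppose that $\nu_\rho$ is stationary for one $\rho\in\,]0,1[$,
and expand $\sum_\alpha[L_\alpha,L_\alpha^*]$ in the orthogonal basis of products of $\sigma_x^\pm$ and $n_x-\rho$ over distinct sites.
The coefficients in each translation class must add up to zero, which is (H1).

The microscopic current and the flux are
$$
w=\cL_0(X_\Lambda),\qquad j(\rho)=\nu_\rho(w).
$$
Thus $j$ is a real polynomial of degree at most $|\Lambda|$. It vanishes at $\rho=0$ and $\rho=1$, because the empty and the full
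sectors are one-dimensional. Here are three examples.

\medskip
\noindent{\sl Scattering on thermal atoms.} Take $L_+=\sqrt{p_+}\,T_0$ and $L_-=\sqrt{p_-}\,T_0^*$ with
$p_-=\e^{-\beta E}p_+>0$, and any $h$. This is a continuous time, many-particle analogue of the scattering in \cite{BDP}.
Both assumptions hold, and $j(\rho)=(p_++p_-)\tanh(\beta E/2)\,\rho(1-\rho)$.

\medskip
\noindent{\sl Nearest neighbor chains.} The models of \cite{AD} are those with $\Lambda=\{0,1\}$ which satisfy (H1).
Their flux is a multiple of $\rho(1-\rho)$. Suppose that it is not zero, so that $j''\neq0$ everywhere. By
\eqref{eq:div}, the $L_\alpha$ generate a non-commutative $*$-subalgebra of
$\fA_\Lambda\simeq\C\oplus M_2(\C)\oplus\C$. Such a subalgebra contains the middle summand, hence $T_0$.
So (H2) is automatic.

\medskip
\noindent{\sl Classical gases.} Let a particle jump from $x$ to an empty site $x+y$ at the rate $\tau_xc_y$, where the
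$c_y\ge0$ are finitely many local functions of $\eta$. The generator of this process is the restriction of $\cL$
to diagonal observables, if we take $h=0$ and the jump operators $\sigma_y^+\sigma_0^-\sqrt{c_y}$ and $n_0$.
Then (H1) is the invariance of the Bernoulli measures. Assumption (H2) holds as soon as every exchange across
the bond $\{0,1\}$ can be performed, inside a fixed window, by allowed jumps and their reversals. An example is
$c_1=1+\gamma(n_{-1}+n_2)$ with $\gamma>-1/2$, whose flux is $\rho(1-\rho)(1+2\gamma\rho)$.

\medskip
We shall also consider $\cL$ on the ring $\Z/N\Z$, and use the following consequence of the Lieb--Robinson bound
\cite{NVZ,BK}. For local $A$ and bounded $t$, deleting from $\cL$ the terms at a distance larger than $r$ from
the support of $A$ changes $\e^{t\cL}A$ by $O(\e^{-r})$ in norm, on $\Z$ and uniformly in $N$. Hence, at bounded
times, truncated correlations in $\nu_\rho$ decay exponentially in space, uniformly in $N$, and converge as
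$N\to\infty$ to those of the infinite system.

\section{Results and discussion}\label{sec:results}

Fix a density $u\in\,]0,1[$ and set $\nu=\nu_u$, $\chi=u(1-u)$ and $v=j'(u)$. The normalized density correlation
$$
S(x,t)=\chi^{-1}\nu\bigl((n_0-u)\,\e^{t\cL}(n_x-u)\bigr)
$$
is real. The relaxation of the mode of wave number $k$, in the moving frame, is measured by
$$
F(k,t)=1-\sum_x\cos\bigl(k(x-vt)\bigr)S(x,t).
$$
With $\bar w=w-j(u)-v(n_0-u)$, the diffusivity and the Onsager coefficient at time $t$ are
$$
D(t)=\frac1t\sum_x(x-vt)^2S(x,t),\qquad
\fL(t)=\frac1t\int_0^t\!\!\int_0^t\sum_x\nu\bigl(\e^{s\cL}(\bar w)\,\tau_x\e^{s'\cL}(\bar w)\bigr)\,\d s\,\d s'.
$$

\begin{theorem}\label{thm:main}
Assume (H1), (H2) and $j''(u)\neq0$. There are constants $0<c<C<\infty$ such that the following
hold for all $t\ge1$.
\begin{enumerate}[\rm 1.]
\item The dynamical exponent is $3/2$: for $|k|\le c\,t^{-2/3}$,
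$$
c\,k^2t^{4/3}\le F(k,t)\le C\,k^2t^{4/3}.
$$
The upper bound holds for all $k\in\R$.
\item For $m=1$ and $m=2$,
$$
c\,t^{2m/3}\le\sum_x|x-vt|^mS(x,t)\le C\,t^{2m/3}.
$$
In particular $c\,t^{1/3}\le D(t)\le C\,t^{1/3}$.
\item The Onsager coefficient satisfies $c\,t^{1/3}\le\fL(t)\le C\,t^{1/3}$.
\end{enumerate}
\end{theorem}

The quantity which is conjectured in \cite{AD} to be infinite is $\liminf_{t\to\infty}\fL(t)$. By the second
example above, Part~3 proves the conjecture for every chain of that paper which carries a current, at every density in $]0,1[$.

For a classical gas, let $K_z(t)$ be the net number of jumps across the bond $\{z,z+1\}$ up to time $t$. The net
number of particles which overtake an observer moving from $0$ to $y\in\Z$ is defined by
$$
\cJ_0(t)=K_0(t),\qquad \cJ_{y-1}(t)-\cJ_y(t)=\eta_y(t).
$$
This is the height function of the associated growth model.

\begin{theorem}\label{thm:current}
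Consider a classical gas satisfying the assumptions of Theorem~\ref{thm:main}, started from $\nu$. There are constants $0<c<C<\infty$ such that, for large $t$,
$$
c\,t^{2/3}\le{\rm Var}\,\cJ_{\lfloor vt\rfloor}(t)\le C\,t^{2/3}.
$$
\end{theorem}

The curvature condition cannot be dropped. If $j''(u)=0$, our estimates give $D(t)\le C(1+\log t)^2$ (see the end of
Section~\ref{sec:proof}, and \cite{QV2} for the classical case). Note also that $S(\cdot,t)$ is not assumed to be
positive, and that no coupling of the gas with itself is used. On the other hand, we obtain exponents only.
We do not prove that $S$ converges to the scaling function of \cite{FS}, and we do not treat gases with correlated
stationary states.

\medskip
{\noindent\bf Remark.} Comparing the resolvents of two exclusion processes is an idea of
Sethuraman \cite{Se}, applied to this problem in \cite{QV1}. It rests on a sector condition for the difference
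of the generators, and so relates models whose fluxes are proportional. The new ingredient here is the use of
Proposition~\ref{prop:Q} to match an arbitrary flux.

\section{Repeated interaction dynamics}\label{sec:ri}

We call $B=\sum_xB_x$ \emph{conservative} if the $B_x$ are the translates of a linear map $B_0:\fD_J\to\fA_J$ such that
$$
B_0(1)=0,\qquad B_0(\cN_Jf)=\cN_JB_0(f).
$$
We let $B_0$ act as the identity on the other tensor factors, so that $J$ can be enlarged at will.
The \emph{flux} of $B$ is the polynomial $\nu_\rho(B_0X_J)$. We call $B$ \emph{stationary} if, on all large rings,
$\tr Bf=0$ for every diagonal $f$. The restriction of $\cL$ to diagonal observables is conservative and
stationary, with flux $j$.

\subsection{Interaction with a single atom}

Couple the bond $\{x,x+1\}$ to a two-level atom, with annihilation operator $b$, through the interaction
$V=T_xb^*+T_x^*b$ of \cite{BDP}. Let the atom start in its ground state $|0\ket$. Then
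$$
\e^{-\i\theta V}|10\ket\otimes|0\ket=\cos\theta\,|10\ket\otimes|0\ket-\i\sin\theta\,|01\ket\otimes|1\ket,
$$
and the three other configurations of the bond are unaffected. After the atom is traced out, a diagonal
observable $f$ becomes $\cR_xf$, where $p=\sin^2\theta$ and
$$
\cR_x=1+p\,g_x,\qquad (g_xf)(\eta)=\eta_x(1-\eta_{x+1})\bigl(f(\eta^{x,x+1})-f(\eta)\bigr).
$$
Here $\eta^{x,x+1}$ is $\eta$ with the two sites exchanged. The operator $\cG=\sum_xg_x$ generates the TASEP.
It is conservative and stationary, with flux $\rho(1-\rho)$. One has
\begin{equation}\label{eq:TL}
g_x^2=-g_x,\qquad g_xg_{x\pm1}g_x=0,\qquad [g_x,g_y]=0\quad\text{for }|x-y|\ge2.
\end{equation}
Indeed, the functions $g_xf$, $g_{x+1}g_xf$ and $g_{x-1}g_xf$ depend on the sites $x,x+1$ only through a factor
$n_x(1-n_{x+1})$, $n_xn_{x+1}$ and $(1-n_x)(1-n_{x+1})$, respectively.

\subsection{Commuting operators with a prescribed flux}

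\begin{proposition}\label{prop:Q}
Let $j$ be a polynomial with $j(0)=j(1)=0$. There is a conservative and stationary operator $Q$ with flux $j$,
which preserves diagonal observables and commutes with $\cG$ on all large rings.
\end{proposition}

The existence of local operators commuting with the TASEP is known \cite{GM}, and Step~1 below is a special case
of a commutation lemma of \cite{FG}. We give a direct construction, since we need the fluxes.

\medskip
\proof {\sl Step 1.} Let fresh atoms interact with $\ell$ consecutive bonds, one after the other. The reduced
dynamics is $\cA_\ell=\cR_\ell\cdots\cR_1$, with $\cA_0=1$. We claim that it commutes with $\cG_\ell=g_1+\dots+g_\ell$.
This is clear for $\ell=1$. If it holds for $\ell-1$, then
\begin{align*}
[\cG_\ell,\cA_\ell]&=\bigl([g_{\ell-1},\cR_\ell]\cR_{\ell-1}+\cR_\ell[g_\ell,\cR_{\ell-1}]\bigr)\cA_{\ell-2}\\
&=[g_{\ell-1}+g_\ell,\cR_\ell\cR_{\ell-1}]\cA_{\ell-2}
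=p^2[g_{\ell-1}+g_\ell,g_\ell g_{\ell-1}]\cA_{\ell-2},
\end{align*}
which vanishes by \eqref{eq:TL}.

{\sl Step 2.} For $|p|<1$ one has $\cR_x^{-1}=1+qg_x$ with $q=-p/(1-p)$, and $g_x\cR_x^{-1}=g_x/(1-p)$.
Define, for $x\le y$,
$$
Y_{x,x}=g_x,\qquad Y_{x,y+1}=p\,g_{y+1}Y_{x,y}+q\,Y_{x,y}\,g_{y+1}.
$$
Then $Y_{x,y}=O(p^{y-x})$ is a combination of words in which each of $g_x,\dots,g_y$ occurs exactly once.
By \eqref{eq:TL}, $g_{y+1}Y_{x,y}g_{y+1}=0$, so that $\cR_{y+1}Y_{x,y}\cR_{y+1}^{-1}=Y_{x,y}+Y_{x,y+1}$.
Moreover $\cR_{y+1}$ commutes with $Y_{x,z}$ for $z<y$. Therefore
\begin{equation}\label{eq:logder}
(\partial_p\cA_\ell)\cA_\ell^{-1}
=\sum_{x=1}^\ell\cR_\ell\cdots\cR_{x+1}\,\frac{g_x}{1-p}\,\cR_{x+1}^{-1}\cdots\cR_\ell^{-1}
=\frac1{1-p}\sum_{1\le x\le y\le\ell}Y_{x,y}.
\end{equation}
Let $Q^{(m)}_x$ be the coefficient of $p^m$ in $(1-p)^{-1}\sum_{y\ge x}Y_{x,y}$. It involves only
$g_x,\dots,g_{x+m}$, and $Q^{(m)}=\sum_xQ_x^{(m)}$ is conservative.

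For an interval $I$, let $C_I$ be the sum of the commutators $[g_z,Y_{x,y}]$ for which $\{z\}\cup[x,y]=I$.
If $\{z\}\cup[x,y]$ is not an interval, the commutator is zero. By Step~1 the operator \eqref{eq:logder} commutes with
$\cG_\ell$, that is, $\sum_{I\subset[1,\ell]}C_I=0$ for all $\ell$. By translation invariance and induction on $|I|$,
every $C_I$ vanishes. On a large ring, $[\cG,Q^{(m)}]$ is the coefficient of $p^m$ in
$(1-p)^{-1}\sum_{|I|\le m+2}C_I$. Hence it is zero.

{\sl Step 3.} On the ring, the signed measure $f\mapsto\tr Q^{(m)}f$ is invariant for the TASEP, since
$\tr Q^{(m)}\cG f=\tr\cG Q^{(m)}f=0$. The TASEP is irreducible at fixed particle number, so this measure is a multiple
of the uniform one in each sector. Since $Q^{(m)}$ annihilates the indicator function of each sector, the multiples are zero.
Thus $Q^{(m)}$ is stationary.

{\sl Step 4.} We compute the flux. Write $X=X_J$ with $J$ large, and note that
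$g_{y+1}X=g_{y+1}n_{y+2}=n_{y+1}(1-n_{y+2})$ and $Y_{0,y}n_{y+2}=0$. The recursion for $Y$ gives
\begin{align*}
Y_{0,y+1}n_{y+2}&=q\,(1-n_{y+2})\,Y_{0,y}n_{y+1},\\
Y_{0,y+1}X&=p\,g_{y+1}Y_{0,y}X+Y_{0,y+1}n_{y+2}.
\end{align*}
By induction, $Y_{0,y}n_{y+1}=q^yn_0(1-n_1)\cdots(1-n_{y+1})$ and
$$
Y_{0,y}X=\sum_{l=0}^yq^lp^{y-l}\,n_0\,\Bigl(\prod_{x=1}^l(1-n_x)\Bigr)\Bigl(\prod_{x=l+1}^yn_x\Bigr)(1-n_{y+1}).
$$
As $(1-p)(1-q(1-\rho))=1-p\rho$, we obtain
$$
\frac1{1-p}\sum_{y\ge0}\nu_\rho(Y_{0,y}X)=\frac{\rho(1-\rho)}{(1-p)(1-q(1-\rho))(1-p\rho)}
=\frac{\rho(1-\rho)}{(1-p\rho)^2}.
$$
The flux of $Q^{(m)}$ is therefore $(m+1)\rho^{m+1}(1-\rho)$. These polynomials span those which vanish at $0$ and $1$, and
we take for $Q$ the corresponding finite combination of the $Q^{(m)}$.
\qed

\section{Comparison with the classical dynamics}\label{sec:comp}

In this section we work on a large ring. The operators which commute with the total particle number form
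a finite dimensional Hilbert space with scalar product $\bra A,B\ket=\nu(A^*B)$ and norm $\|\cdot\|$.
The constants $c,C$ may change from line to line. They never depend on $N$, on the wave number $k$, or on the Laplace
variable $\lambda\in\,]0,1]$, and $N$ is always taken large given $k$ and $\lambda$. A tilde marks quantities attached to the TASEP.

\subsection{Dirichlet forms}

For an interval $J$, consider the three subalgebras
$$
\{\text{functions of }\cN_J\}\otimes\fD_{J^c}\ \subset\ \fD_J\otimes\fD_{J^c}\ \subset\ \fA_J\otimes\fD_{J^c},
$$
and let $E_J$, $\Pi$ and $P_J$ be the respective orthogonal projections. Since $\nu$ is a trace, they are
conditional expectations. On diagonal observables, $E_J$ is the average over the permutations of $J$.

Set $\cE(A)=-\Re\bra A,\cL A\ket$. We apply the stationary state $\nu$ to the identity
$$
\cL(A^*A)-A^*\cL(A)-\cL(A^*)A=\sum_{\alpha,x}[L_{\alpha,x},A]^*[L_{\alpha,x},A].
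$$
Since $\cE(A^*)=\cE(A)$, this gives
$$
\cE(A)=\frac14\sum_{\alpha,x}\bigl(\|[L_{\alpha,x},A]\|^2+\|[L_{\alpha,x}^*,A]\|^2\bigr).
$$
In particular $\e^{t\cL}$ is a contraction. For diagonal $f$ one has
$$
\wt\cE(f)=-\Re\bra f,\cG f\ket=\sum_x\|(1-E_{\{x,x+1\}})f\|^2 .
$$
The symmetric simple exclusion process on $J$ has a spectral gap at least $c|J|^{-2}$, uniformly in the number of
particles \cite{Qu}. Summing the corresponding Poincar\'e inequality over the translates of $J$ yields
\begin{equation}\label{eq:gap}
\sum_x\|(1-E_{J+x})f\|^2\le C|J|^3\,\wt\cE(f).
\end{equation}

\begin{lemma}\label{lem:forms}
{\rm 1.} For each interval $J$, $\sum_x\|(P_{J+x}-E_{J+x})A\|^2\le C_J\,\cE(A)$.

\noindent{\rm 2.} One has $\wt\cE(\Pi A)\le C\cE(A)$ for all $A$, and $\cE(f)\le C\wt\cE(f)$ for diagonal $f$.
\end{lemma}

\proof 1. We first show that
\begin{equation}\label{eq:locP}
\|(P_J-E_J)A\|^2\le C_J\sum_{\{y,y+1\}\subset J}\bigl(\|[T_y,A]\|^2+\|[T_y^*,A]\|^2\bigr).
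\end{equation}
The projection $P_J$ commutes with left and right multiplication by $\fA_J$, so we may assume that $A=P_JA$.
Fixing the configuration outside $J$, we may then assume that $A\in\fA_J$. If the right hand side vanishes, then $A$
commutes with the $[T_y,T_y^*]=n_{y+1}-n_y$ and with $\cN_J$, so it is diagonal. Since it commutes with the $T_y$, it is a
function of $\cN_J$, and the left hand side vanishes too. As $\fA_J$ is finite dimensional, \eqref{eq:locP} follows.

By (H2) and the Leibniz rule, $\|[T_y,A]\|$ and $\|[T_y^*,A]\|$ are bounded by a constant times the sum of the
$\|[L_{\alpha,z},A]\|+\|[L_{\alpha,z}^*,A]\|$ over $\alpha$ and $|z-y|\le C$. Summing \eqref{eq:locP} over translates gives Part~1.

2. The first bound follows from Part~1 with $J=\{0,1\}$, because $(1-E_J)\Pi=\Pi(P_J-E_J)$. The second one follows from
\eqref{eq:gap}, because $L_{\alpha,x}$ and $L^*_{\alpha,x}$ commute with $E_{\Lambda+x}f$.
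\qed

We shall use the norms
$$
\|A\|_+^2=\lambda\|A\|^2+\cE(A),\qquad \|A\|_-=\sup_{\|A'\|_+\le1}|\bra A',A\ket|.
$$
Note that $\|A\|_-\le\lambda^{-1/2}\|A\|$, and hence $\|\lambda A\|_-\le\|A\|_+$.

\subsection{Operators with vanishing flux}

The next lemma extends the sector condition for mean zero exclusion processes, see \cite{Va}.

\begin{lemma}\label{lem:sector}
Let $B$ be conservative and stationary, with identically vanishing flux. Then
$\|Bf\|_-\le C\,\wt\cE(f)^{1/2}$ for all diagonal $f$.
\end{lemma}

\proof Define $d\in\fD_J$ by $\tr B_0f=\tr(df)$. Since $B_0$ commutes with multiplication by $\cN_J$, we also have
$\nu_\rho(B_0f)=\nu_\rho(df)$. Stationarity means that $\sum_x\tau_xd=0$ on large rings. In the expansion of $d$ in
monomials of the $n_x$, the coefficients in each translation class therefore add up to zero.
Hence $d=\tau_1a-a$, with $a\in\fD_I$ for some interval $I$. The flux of $B$ equals
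$$
\sum_xx\,\nu_\rho\bigl((n_x-\rho)(\tau_1a-a)\bigr)=\sum_x\nu_\rho\bigl((n_x-\rho)a\bigr)
=\rho(1-\rho)\,\partial_\rho\nu_\rho(a).
$$
After subtracting a constant from $a$, we thus have $\nu_\rho(a)=0$ for all $\rho$. Equivalently, $E_Ia=0$.

It follows that $U_0f=E_I(af)$ defines a conservative operator, with $\tr U_0f=\tr(af)$. Set $B_x'=B_x-U_{x+1}+U_x$, and
enlarge $J$ so that it contains $I$ and $I+1$. Then $B=\sum_xB_x'$, and $\tr B_0'f=0$ for every $f\in\fD_J$.
Since $B_0'$ commutes with multiplication by $\cN_J$, it annihilates the functions of $\cN_J$ and its range is orthogonal to them.
On the ring this reads $B_0'=(P_J-E_J)B_0'(1-E_J)$, and so
$$
|\bra A,Bf\ket|\le C\sum_x\|(P_{J+x}-E_{J+x})A\|\,\|(1-E_{J+x})f\|.
$$
We conclude with the Cauchy--Schwarz inequality, Lemma~\ref{lem:forms} and \eqref{eq:gap}.
\qed

\subsection{Terms of cubic order}

For $k\in2\pi\Z/N$ and $a\in\fA_J$ we set
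$$
\widehat a=(N\chi)^{-1/2}\sum_x\e^{\i kx}\tau_x\bigl(a-\nu(a)\bigr).
$$
Since $\nu$ is a product state, $\|\widehat a\|\le C|J|^{1/2}\|a\|$. The following estimate is a form of the
multiscale argument of Gon\c{c}alves and Jara \cite{GJ}. We write $\ell_\lambda=1+\log(1/\lambda)$.

\begin{lemma}\label{lem:cubic}
Let $a$ be local and diagonal. If the first two derivatives of $\rho\mapsto\nu_\rho(a)$ vanish at $u$, then
$\|\widehat a\|_-\le C\ell_\lambda$.
\end{lemma}

\proof We may assume that $\nu(a)=0$. Write $a=\sum_Za_Z\prod_{x\in Z}(n_x-u)$ and $s_m=\sum_{|Z|=m}a_Z$. Then
$\nu_\rho(a)=\sum_ms_m(\rho-u)^m$, so that $s_0=s_1=s_2=0$. If $J$ contains the support of $a$, averaging over permutations
gives
$$
\|E_Ja\|^2=\sum_{m\ge3}|s_m|^2\chi^m\binom{|J|}m^{-1}\le C|J|^{-3}.
$$
Take nested intervals $J_0\subset\dots\subset J_r$ containing the support of $a$, with $|J_i|=2^i|J_0|$, and stop as soon as
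$|J_r|\ge\lambda^{-1/2}$. Then $r\le C\ell_\lambda$. Set $a_{-1}=a$, $a_i=E_{J_i}a$ and $\delta_i=a_{i-1}-a_i$. One has $E_{J_i}\delta_i=0$ and
$\|\delta_i\|\le C|J_i|^{-3/2}$. By \eqref{eq:gap} and Lemma~\ref{lem:forms},
$$
|\bra A,\widehat\delta_i\ket|\le CN^{-1/2}\|\delta_i\|\sum_x\|(1-E_{J_i+x})\Pi A\|\le C\,\wt\cE(\Pi A)^{1/2}\le C\|A\|_+ .
$$
Moreover $\|\widehat a_r\|_-\le C\lambda^{-1/2}|J_r|^{-1}\le C$. The lemma follows, since $a=a_r+\sum_{i=0}^r\delta_i$.
\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The density mode $\phi=\widehat{n_0}$ is a unit vector with $\wt\cE(\phi)=1-\cos k$. Set
$$
M=\cL-\i kv,\qquad F_N(k,t)=1-\Re\bra\phi,\e^{tM}\phi\ket,\qquad G_N(k,t)=\|\e^{tM}\phi-\phi\|^2 .
$$
If $k_N\in2\pi\Z/N$ tends to $k\in\R$, the Lieb--Robinson bound shows that $F_N(k_N,t)\to F(k,t)$, and that $G_N(k_N,t)$ has a
limit $G(k,t)$. Since $\e^{tM}$ is a contraction, $0\le G\le2F\le4$. We define
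$$
\Phi(k,\lambda)=\lambda\int_0^\infty\e^{-\lambda t}F(k,t)\,\d t,
$$
which is the limit of its analogue $\Phi_N$ on the ring. For the TASEP we use $\wt M=\cG-\i k\wt v$, with $\wt v=1-2u$,
acting on diagonal observables.

We need one result on the TASEP, due to Bal\'azs and Sepp\"al\"ainen \cite{BS}: the function $\wt S(\cdot,t)$ is the law of
the position of a second class particle, and for $1\le m<3$ and $t\ge t_0$,
\begin{equation}\label{eq:BS}
c\,t^{2m/3}\le\sum_x|x-\wt vt|^m\wt S(x,t)\le C\,t^{2m/3}.
\end{equation}

\begin{lemma}\label{lem:tasep}
There are $c_0,C_0,\lambda_0>0$ such that, for $|k|\le\lambda^{2/3}$,
$$
\wt\Phi(k,\lambda)\le C_0k^2\lambda^{-4/3}\quad\text{if }\lambda\le1,\qquad
\wt\Phi(k,\lambda)\ge c_0k^2\lambda^{-4/3}\quad\text{if }\lambda\le\lambda_0.
$$
\end{lemma}

\proof The case $m=2$ of \eqref{eq:BS} gives $\wt F(k,t)\le Ck^2(1+t)^{4/3}$, hence the upper bound. By the cases $m=1,2$, there is
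$\delta>0$ such that, for $t\ge t_0$, the event $\delta\le t^{-2/3}|x-\wt vt|\le\delta^{-1}$ has $\wt S(\cdot,t)$-probability at least $c$.
Thus $\wt F(k,t)\ge ck^2t^{4/3}$ when $t\ge t_0$ and $|k|t^{2/3}\le\delta$. Integration over
$\delta^{3/2}/2\le\lambda t\le\delta^{3/2}$ gives the lower bound.
\qed

\subsection{Resolvent estimates}

\begin{proposition}\label{prop:laplace}
The bounds of Lemma~\ref{lem:tasep} hold for $\Phi$, with other constants.
\end{proposition}

\proof Fix $\lambda$ and $0<|k|\le\lambda^{2/3}$. We work on a large ring, with an admissible wave number close to $k$ and no larger in modulus, which we
still call $k$. After adjusting $c_0$ and $C_0$ by a factor $2$, Lemma~\ref{lem:tasep} applies to $\wt\Phi_N$ at the two values of the
Laplace variable used below. Set
$$
\varepsilon=|k|\lambda^{-1/6},\qquad \psi=\lambda(\lambda-M)^{-1}\phi,\qquad\wt\psi_\lambda=\lambda(\lambda-\wt M)^{-1}\phi .
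$$
Note that $|k|\ell_\lambda/\varepsilon$ is bounded and tends to $0$ with $\lambda$. From $M\psi=\lambda(\psi-\phi)$ we get
\begin{equation}\label{eq:energy}
\lambda\Phi_N=\lambda\,\Re\bra\phi,\phi-\psi\ket=\lambda\|\psi-\phi\|^2+\cE(\psi).
\end{equation}
Hence $(\lambda\Phi_N)^{1/2}$ and $\|\psi-\phi\|_+$ differ by at most $\cE(\phi)^{1/2}\le C|k|$. It therefore suffices to prove that
$\|\psi-\phi\|_+\le C\varepsilon$ and, for small $\lambda$, that $\|\psi-\phi\|_+\ge c\varepsilon$.

The identity \eqref{eq:energy} for the TASEP, with Lemmas~\ref{lem:tasep} and~\ref{lem:forms}, yields
\begin{equation}\label{eq:tpsi}
\|\wt\psi_\lambda-\phi\|_++\wt\cE(\wt\psi_\lambda)^{1/2}\le C\varepsilon.
\end{equation}
One has $\Re\bra A,(\lambda-M)A\ket=\|A\|_+^2$, and $\Re\bra f,(\lambda-\wt M)f\ket\ge c\|f\|_+^2$ for diagonal $f$. Consequently
\begin{equation}\label{eq:res}
\|(\lambda-M)^{-1}A\|_+\le\|A\|_-,\qquad\|(\lambda-\wt M)^{-1}f\|_+\le C\|f\|_- .
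\end{equation}

{\sl Step 1. The action of $M$ on $\phi$ and $\wt\psi_\lambda$.} Let $Q$ be the operator of Proposition~\ref{prop:Q} with the same flux
$j$ as $\cL$. Lemma~\ref{lem:sector} applies to $\cL-Q$. For any conservative $B$, the vector $B\phi$ is the Fourier mode of
$B_0(\sum_{y\in J}\e^{\i ky}n_y)$. Since $B_0\cN_J=0$, we have, in the norm $\|\cdot\|$,
\begin{equation}\label{eq:Bphi}
B\phi=\i k\,\widehat{B_0X_J}+O(k^2).
\end{equation}
Put $\kappa=-j''(u)/2$ and $r=(Q-\i kv)\phi-\kappa\wt M\phi$. By \eqref{eq:Bphi}, $r=\i k\,\widehat a+O(k^2)$, where $a$ is local, diagonal,
independent of $k$, and
$$
\nu_\rho(a)=j(\rho)-v\rho-\kappa\bigl(\rho(1-\rho)-\wt v\rho\bigr).
$$
The first two derivatives of this function vanish at $u$. Lemma~\ref{lem:cubic} and the inequality $k^2\lambda^{-1/2}\le|k|$ give
$\|r\|_-\le C|k|\ell_\lambda$. Adding $(\cL-Q)\phi$ to $r$, we obtain
\begin{equation}\label{eq:Mphi}
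\|M\phi-\kappa\wt M\phi\|_-\le C|k|\ell_\lambda .
\end{equation}
Now $Q$ commutes with $\wt M$, so that
$$
(Q-\i kv)\wt\psi_\lambda=\lambda(\lambda-\wt M)^{-1}(\kappa\wt M\phi+r)
=\kappa\lambda(\wt\psi_\lambda-\phi)+\lambda(\lambda-\wt M)^{-1}r.
$$
By \eqref{eq:tpsi} and \eqref{eq:res}, the right hand side is $O(\varepsilon)$ in the norm $\|\cdot\|_-$. So is $(\cL-Q)\wt\psi_\lambda$, by
Lemma~\ref{lem:sector} and \eqref{eq:tpsi}. This proves the main estimate,
\begin{equation}\label{eq:key}
\|M\wt\psi_\lambda\|_-\le C\varepsilon .
\end{equation}

{\sl Step 2. Upper bound.} One has $(\lambda-M)(\psi-\wt\psi_\lambda)=\lambda(\phi-\wt\psi_\lambda)+M\wt\psi_\lambda$. By \eqref{eq:tpsi},
\eqref{eq:res} and \eqref{eq:key}, $\|\psi-\wt\psi_\lambda\|_+\le C\varepsilon$. Hence $\|\psi-\phi\|_+\le C\varepsilon$.

{\sl Step 3. Lower bound.} Fix $K>1$ such that $C_0K^{-1/3}\le c_0/2$. For $\lambda\le\min(\lambda_0,K^{-1})$ set
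$f=\wt\psi_\lambda-\wt\psi_{K\lambda}$. The norms $\|\cdot\|_\pm$ at $\lambda$ and at $K\lambda$ are equivalent, so \eqref{eq:tpsi} and \eqref{eq:key}
give $\|f\|_++\|Mf\|_-\le C\varepsilon$. The form $\cE$ is that of $-(M+M^*)/2$, whence $\|(M+M^*)f\|_-\le2\|f\|_+$.
It follows that $\|(\lambda-M^*)f\|_-\le C\varepsilon$. Since $M\phi=(\lambda-M)(\psi-\phi)$,
\begin{equation}\label{eq:dual}
|\bra f,M\phi\ket|\le C\varepsilon\,\|\psi-\phi\|_+ .
\end{equation}
On the other hand, $-\Re\bra\wt M\wt\psi_\lambda,\phi\ket=\lambda\wt\Phi_N(k,\lambda)$, and our choice of $K$ implies
$$
-\Re\bra\wt Mf,\phi\ket=\lambda\wt\Phi_N(k,\lambda)-K\lambda\wt\Phi_N(k,K\lambda)\ge\frac{c_0}2\varepsilon^2 .
$$
Moreover $|\bra\wt Mf,\phi\ket+\bra f,\wt M\phi\ket|\le2\wt\cE(f)^{1/2}\wt\cE(\phi)^{1/2}\le C|k|\varepsilon$. With \eqref{eq:Mphi} we find
$$
|\bra f,M\phi\ket|\ge\frac{|\kappa|c_0}2\varepsilon^2-C|k|\ell_\lambda\,\varepsilon .
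$$
As $\kappa\neq0$, this is at least $c\varepsilon^2$ for small $\lambda$. By \eqref{eq:dual}, $\|\psi-\phi\|_+\ge c\varepsilon$.
\qed

\subsection{Estimates at fixed time}

We drop $k$ from the notation. On the ring,
$$
F_N(s+t)-F_N(s)-F_N(t)=-\Re\bra(1-\e^{sM^*})\phi,(1-\e^{tM})\phi\ket,
$$
and $\|(1-\e^{sM^*})\phi\|^2\le2F_N(s)$. In the limit $N\to\infty$ we get
\begin{equation}\label{eq:subadd}
|F(s+t)-F(s)-F(t)|\le\sqrt{2F(s)G(t)}\le2\sqrt{F(s)F(t)}.
\end{equation}
In particular $F(t)\le2F(s)+2F(t-s)$ for $0\le s\le t$. Averaging over $s$ gives
\begin{equation}\label{eq:taub}
F(t)\le\frac4t\int_0^tF(s)\,\d s\le4\e\,\Phi(1/t).
\end{equation}
By Proposition~\ref{prop:laplace}, $F(t)\le Ck^2t^{4/3}$ for $t\ge1$ and $|k|\le t^{-2/3}$. For larger $|k|$ this follows from $F\le2$.
Since \eqref{eq:subadd} also implies $\sqrt{F(s)}\le\sqrt{F(s+1)}+\sqrt{F(1)}$, we have
$$
F(s)\le C_1k^2\max(s,1)^{4/3}\qquad\text{for all }s\ge0,\ k\in\R .
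$$

Fix $t\ge1$. Applying the first inequality in \eqref{eq:subadd} $\lfloor s/t\rfloor$ times, we obtain, for all $s\ge0$,
$$
F(s)\le C_1k^2t^{4/3}\Bigl(1+\frac st\Bigr)+\frac st\,\sqrt{2C_1}\,|k|\,s^{2/3}\sqrt{G(t)}.
$$
We integrate this against $\lambda\e^{-\lambda s}\d s$ with $\lambda=\delta/t$. For small $\delta$ and $|k|\le(\delta/t)^{2/3}$, the lower bound of
Proposition~\ref{prop:laplace} yields
$$
c\,\delta^{-4/3}k^2t^{4/3}\le C_1(1+\delta^{-1})k^2t^{4/3}+C\delta^{-5/3}|k|\,t^{2/3}\sqrt{G(t)}.
$$
Fix $\delta$ so small that the first term on the right is at most half of the left hand side. We conclude that
\begin{equation}\label{eq:FG}
c\,k^2t^{4/3}\le G(k,t)\le2F(k,t)\le C\,k^2t^{4/3}\qquad\text{for }t\ge1,\ |k|\le(\delta/t)^{2/3}.
\end{equation}
This proves Part~1.

Conservation of the particle number gives $\sum_xS(x,t)=1$. Together with the exponential decay of $S(\cdot,t)$ and the formula
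$|y|=\pi^{-1}\int_\R(1-\cos ky)k^{-2}\,\d k$, this implies
$$
\sum_x(x-vt)^2S(x,t)=\lim_{k\to0}\frac{2F(k,t)}{k^2},\qquad
\sum_x|x-vt|\,S(x,t)=\frac1\pi\int_\R\frac{F(k,t)}{k^2}\,\d k .
$$
Part~2 now follows from Part~1 and from $0\le F\le2$.

By \eqref{eq:Bphi}, $M\phi=\i k\,\widehat{\bar w}+O(k^2)$. At fixed $t$, and uniformly in $N$, we therefore have
$$
\e^{tM}\phi-\phi=\int_0^t\e^{sM}M\phi\,\d s=\i k\int_0^t\e^{s\cL}\,\widehat{\bar w}\,\d s+O(k^2).
$$
We take the square of the norm, let $N\to\infty$ and then $k\to0$. By the exponential decay of correlations,
$k^{-2}G(k,t)\to\chi^{-1}t\,\fL(t)$. Part~3 follows from \eqref{eq:FG}, and Theorem~\ref{thm:main} is proved.
\qed

Finally, suppose that $j''(u)=0$. Then \eqref{eq:Mphi} and \eqref{eq:res} give $\|\psi-\phi\|_+\le C|k|\ell_\lambda$. By \eqref{eq:energy} and
\eqref{eq:taub} we obtain $D(t)\le C(1+\log t)^2$, as stated in Section~\ref{sec:results}.

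\section{Current statistics}\label{sec:current}

Theorem~\ref{thm:current} rests on the identity
\begin{equation}\label{eq:var}
{\rm Var}\,\cJ_y(t)=\chi\sum_x|x-y|\,S(x,t),
\end{equation}
which is known for a class of deposition models \cite{BS2}. To check it in our setting, take $\ell>|y|$. Let $A$ and $B$ be the numbers of particles
in $]-\ell,0]$ and $]0,\ell]$ at time $0$. Let $A'$ and $B'$ be the numbers in $]-\ell,y]$ and $]y,\ell]$ at time $t$. Then
$$
A-A'=\cJ_y(t)-K_{-\ell}(t),\qquad B'-B=\cJ_y(t)-K_\ell(t).
$$
In the graphical construction of the process, $K_z(t)$ is an $L^2$-limit, uniformly in $z$, of functions of the initial data and of the Poisson
clocks near $z$. Hence $K_{-\ell}(t)$, $\cJ_y(t)$ and $K_\ell(t)$ become uncorrelated as $\ell\to\infty$, and
${\rm Cov}(A-A',B'-B)\to{\rm Var}\,\cJ_y(t)$.

Since $\nu$ is a stationary product measure, ${\rm Cov}(A,B)={\rm Cov}(A',B')=0$. The above covariance is thus equal to
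${\rm Cov}(A,B')+{\rm Cov}(A',B)$. These two terms converge to $\chi\sum_x(x-y)_+S(x,t)$ and $\chi\sum_x(y-x)_+S(x,t)$, which proves \eqref{eq:var}.

Now take $y=\lfloor vt\rfloor$. By \eqref{eq:var}, the number $\chi\sum_x|x-vt|S(x,t)$ is a convex combination of the variances of $\cJ_y(t)$ and
$\cJ_{y+1}(t)$. These two random variables differ by at most $1$, and so do their standard deviations. Theorem~\ref{thm:current} follows from
Part~2 of Theorem~\ref{thm:main} with $m=1$.
\qed

\end{document}
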